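\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\Sp{\mathbb{S}}
\def\e{\epsilon}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\cI{\mathcal{I}}
\def\cE{\mathcal{E}}
\def\cV{\mathcal{V}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\sg}[1]{^{\langle #1\rangle}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\allowdisplaybreaks

\title{\bf Stability of conformally invariant extension inequalities\\ with constants of optimal order}
\author{Claude}
\date{Autonomous unpublished manuscript}

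\begin{document}
\maketitle

{\noindent\small{\bf Abstract:} We prove quantitative stability for the conformally invariant extension operators $L^p(\Sp^{n-1})\to L^q(\B^n)$ for all $n\ge2$, $1<p<\infty$ and $q>\max\{p,p'\}$, the whole range in which they are bounded. The remainder term is equivalent to the deficit, and the best stability constant equals $(1-1/p)(1-p/q)$ up to an absolute factor. The corresponding theorem for the adjoints is obtained by duality. This strengthens results of Frank, Peteranderl and Read and of Yang and Zhang, whose constants come from compactness.

\medskip
\noindent{\bf 2020 MSC:} Primary 26D15, 47G10; Secondary 49J40, 43A85

\medskip
\noindent{\bf Keywords:} Stability constants, conformally invariant extensions, Markov operators}

\tableofcontents

\section{Introduction}

Carleman \cite{Carleman} derived the isoperimetric inequality for minimal discs from the estimate
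\begin{equation}\label{carleman}
\frac1\pi\int_{\B^2}e^{2w}\le\Big(\int_{\Sp^1}e^w\ud\sigma\Big)^2,\qquad w\text{ subharmonic}.
\end{equation}
Here and below, spheres carry the normalized surface measure $\sigma$. Hang, Wang and Yan \cite{HWY} found its counterpart for $n\ge3$: the norm of the harmonic extension from $L^{\frac{2(n-1)}{n-2}}(\Sp^{n-1})$ to $L^{\frac{2n}{n-2}}(\B^n)$ is attained at the constants. Up to a factor, their operator and its adjoint are the members $(\alpha,\beta)=(0,1)$ of the families
\[
Q_{\alpha,\beta}u(\xi)=\int_{\Sp^{n-1}}H(\xi,\eta)u(\eta)\ud\sigma(\eta),\qquad
S_{\alpha,\beta}v(\eta)=\int_{\B^n}H(\xi,\eta)v(\xi)\ud\xi,
\]
where $H(\xi,\eta)=\big(\frac{1-|\xi|^2}{2}\big)^{\beta}|\xi-\eta|^{\alpha-n}$. The conformal exponents are
\[
p=\frac{2(n-1)}{n+\alpha-2},\qquad q=\frac{2n}{n-\alpha-2\beta},
\]
and we use $(p,q)$ and $(\alpha,\beta)$ interchangeably. Put $c_{\alpha,\beta}=\|Q_{\alpha,\beta}1\|_q$ and define the deficits
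\[
\delta(u)=1-\frac{\|Q_{\alpha,\beta}u\|_q^p}{c_{\alpha,\beta}^p\|u\|_p^p},\qquad
\delta^*(v)=1-\frac{\|S_{\alpha,\beta}v\|_{p'}^{q'}}{c_{\alpha,\beta}^{q'}\|v\|_{q'}^{q'}}.
\]
They are invariant under the M\"obius transformations $\Psi$ of $\B^n$, which act by
\[
u_\Psi=|\Psi'|^{(n-1)/p}\,u\circ\Psi,\qquad v_\Psi=|\Psi'|^{n/q'}\,v\circ\Psi,
\]
with $|\Psi'|$ the conformal factor. Let $\omega=(Q_{\alpha,\beta}1/c_{\alpha,\beta})^{q-1}$. After work of S.~Chen \cite{SChen}, Dou and Zhu \cite{DZ}, and Dou, Guo and Zhu \cite{DGZ} on particular lines in the $(\alpha,\beta)$-plane, Gluck proved the following.

\begin{thmA}[Gluck \cite{Gluck}]
Let $n\ge3$ and
\begin{equation}\label{gluck}
\beta\ge0,\qquad 0<\alpha+\beta<n-\beta,\qquad \frac{n-\alpha-2\beta}{2n}+\frac{n-\alpha}{2(n-1)}<1.
\end{equation}
Then $\delta\ge0$ and $\delta^*\ge0$, with equality exactly at the multiples of $1_\Psi$ and of $\omega_\Psi$, respectively.
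\end{thmA}

A quantitative form was obtained by Frank, Peteranderl and Read for the harmonic extension, and then by Yang and Zhang under \eqref{gluck}.

\begin{thmB}[\cite{FPR}, {\cite[Theorems 1.1 and 1.2]{YZ}}]
Let $n\ge3$ and assume \eqref{gluck}. There is $c=c(n,\alpha,\beta)>0$ such that
\begin{align*}
\delta(u)&\ge c\inf_{\lambda,\Psi}\big(\|\lambda u_\Psi-1\|_p^p+\|\lambda u_\Psi-1\|_2^2\big)&&\text{if }p\ge2,\\
\delta(u)&\ge c\inf_{\lambda,\Psi}\|\lambda u_\Psi-1\|_p^2&&\text{if }p<2,
\end{align*}
and $\delta^*(v)\ge c\inf_{\lambda,\Psi}\|\lambda v_\Psi-\omega\|_{q'}^2$.
\end{thmB}

The exponents in Theorem B are optimal. Its proof follows Bianchi and Egnell \cite{BE} and Figalli and Zhang \cite{FZ} in arguing by compactness, so it gives no information on $c$. For the Sobolev inequality, Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} showed that the stability constant has order $1/n$. The same order was found by Chen, Lu and Tang \cite{CLT} for the fractional Sobolev and Hardy--Littlewood--Sobolev (HLS) inequalities of fixed order, and by Zhou and Zou \cite{ZZ} for the $p$-Sobolev inequality with fixed $p$. We know of no effective bound for the extension operators, even in the harmonic case.

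In this paper we determine the order of the stability constant in all three parameters $n,p,q$ at once. We assume only that
\begin{equation}\label{range}
n\ge2,\qquad 1<p<\infty,\qquad \max\{p,p'\}<q<\infty .
\end{equation}
Write $a\sg{r}=|a|^r\operatorname{sgn}a$. We measure the distance to the optimizers in the sense of Hellinger:
\[
D(u)=\inf_{\lambda\in\R,\Psi}\big\|(\lambda u_\Psi)\sg{p/2}-1\big\|_{L^2(\Sp^{n-1})},\qquad
D^*(v)=\inf_{\lambda\in\R,\Psi}\big\|(\lambda v_\Psi)\sg{q'/2}-\omega^{q'/2}\big\|_{L^2(\B^n)}.
\]
Such distances have been used for H\"older's inequality \cite{Aldaz} and for Brascamp--Lieb inequalities \cite{Ammari}.

\begin{thm}\label{T1}
There is an absolute constant $c_0>0$ such that, under \eqref{range}, every nonzero $u\in L^p(\Sp^{n-1})$ satisfies
\begin{equation}\label{main}
\frac{c_0}{p'}\Big(1-\frac pq\Big)D(u)^2\le\delta(u)\le4p\,D(u)^2 .
\end{equation}
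For each $(n,p,q)$, the first inequality fails if $c_0$ is replaced by a number larger than $16$.
\end{thm}

\begin{rem}
(a) The range is optimal, since $Q_{\alpha,\beta}1\notin L^q$ for $q\le\max\{p,p'\}$. It is larger than \eqref{gluck}: the condition $q>p'$ means $\beta>-1/q$, so negative $\beta$ is allowed.

(b) By \eqref{main}, any valid remainder term is at most a multiple of $D^2$. The functional $D^2$ dominates those of Theorem B, and for $p<2$ it is strictly stronger; see Subsection \ref{S32}. A comparable quantity occurs inside the local arguments of \cite{FPR,YZ}.

(c) For the harmonic extension $1-p/q=1/n$, so the best constant has order exactly $1/n$.

(d) The proof is effective, but we have not computed $c_0$. We do not determine the exact value of the best constant.
\end{rem}

We follow the scheme of \cite{DEFFL}: a local estimate, proved by cutting the function at suitable heights, is made global by rearrangement. Uniformity in $n,p,q$ raises two problems.
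\begin{itemize}
\item[(1)] The spectral gap must be of order $1-p/q$, whereas \cite{YZ} gives only its positivity.
\item[(2)] Large values of the perturbation must be controlled for a nonlocal operator, with no loss as $p\to\infty$ or $q/p\to1$.
\end{itemize}
For (1) we view the extension as an eigenfunction on hyperbolic space and derive a recursion for the eigenvalues. For (2) we normalize the operator to be Markov. We then select a worst perturbation, in the spirit of \cite{CL}, and show that if it had very large values, its second variation would contradict the HLS inequality.

Both \cite{FPR} and \cite{YZ} treat the adjoint by a separate analysis, and both point out that Carlen's duality theory \cite{Carlen} does not seem to give the optimal exponents. With the distances above, a short duality argument suffices.

\begin{thm}\label{T2}
There is an absolute constant $c_0>0$ such that, under \eqref{range}, every nonzero $v\in L^{q'}(\B^n)$ satisfies
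\[
\frac{c_0}{q}\Big(1-\frac pq\Big)D^*(v)^2\le\delta^*(v)\le8\,D^*(v)^2 .
\]
For each $(n,p,q)$, the first inequality fails if $c_0$ is replaced by a number larger than $16$.
\end{thm}

Since $c_0$ is absolute, Theorem \ref{T1} survives at the boundary of \eqref{range}. Let $d=n-1$, let $\mathrm dV$ be the volume of the hyperbolic metric $4|\mathrm d\xi|^2/(1-|\xi|^2)^2$, and put
\[
P(\xi,\eta)=\frac{1-|\xi|^2}{|\xi-\eta|^2},\qquad \cP_su(\xi)=\int_{\Sp^d}P(\xi,\eta)^su(\eta)\ud\sigma(\eta).
\]
For $1<p<2$, let $\cI_p$ be the operator on $\Sp^d$ with kernel proportional to $|\eta-\eta'|^{-2d/p'}$ and with $\cI_p1=1$.

\begin{cor}\label{C}
Let $d\ge1$.
\begin{itemize}
\item[(1)] If $1<p<2$ and $\|u\|_p=1$, then
\[
1-\int u\,\cI_pu\ud\sigma\ge\frac{c_0}4(p-1)(2-p)D(u)^2.
\]
\item[(2)] Let $k>1$, and let $\nu_k$ be the probability measure on $\B^n$ which is proportional to $\exp(-k\int P^d\log P^d\ud\sigma)\ud V$. If $w\in L^1(\Sp^d)$ and $\int e^w\ud\sigma=1$, then
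\[
1-\|e^{\cP_dw}\|_{L^k(\nu_k)}\ge c_0\Big(1-\frac1k\Big)\inf_{\lambda,\Psi}\big\|\lambda|\Psi'|^{d/2}e^{w\circ\Psi/2}-1\big\|_2^2 .
\]
\end{itemize}
\end{cor}

Part (1) extends the HLS estimate of \cite{CLT} to a bound that is uniform in the dimension and the order together. Part (2) is a stable form of the weighted Carleman inequalities of Chen, Gui and Zhang \cite{CGZ}. The case $n=k=2$ corresponds to \eqref{carleman}.

\medskip
\textbf{Notation}: Functions are real-valued. The letters $c,C$ denote positive \emph{absolute} constants, which may change from line to line. We put
\[
d=n-1,\qquad s=d/p',\qquad t=d/p,\qquad k=q/p,\qquad \kappa=1-p/q,
\]
and $\cH=\operatorname{span}\{1,\eta_1,\dots,\eta_n\}$. The symbol $Y_l$ stands for a spherical harmonic of degree $l$, and $(a)_l$ for the rising factorial.

\medskip
Section \ref{S2} proves \eqref{main}. Subsection \ref{S21} contains the sharp inequality and the rearrangement argument, Subsection \ref{S22} the spectral and local estimates, and Subsection \ref{S23} combines them. Section \ref{S3} treats the adjoint and then the optimality of both theorems. The appendix records the facts on conformal invariance and on $\cP_s$ that we use.

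\section{Stability for the extension operator}\label{S2}

\subsection{The sharp inequality and rearrangement}\label{S21}

Since $s=\frac{n-\alpha}2$ and $\beta=s-n/q$, we have $Q_{\alpha,\beta}u=2^{-\beta}(1-|\xi|^2)^{-n/q}\cP_su$. Near the boundary, $\phi=\cP_s1$ is comparable to $(1-|\xi|)^{\min\{s,t\}}$, with an extra factor $|\log(1-|\xi|)|$ if $s=t$. So $\int\phi^q\ud V<\infty$ exactly when $q>\max\{p,p'\}$. Set
\[
K_pu=\frac{\cP_su}{\phi},\qquad \mathrm d\mu_q=\frac{\phi^q\ud V}{\int\phi^q\ud V},\qquad
N_q(u)=\|K_pu\|_{L^q(\mu_q)}=\frac{\|Q_{\alpha,\beta}u\|_q}{c_{\alpha,\beta}} .
\]
For $1<r<2$ one has $\cI_rY_l=\lambda_l(r)Y_l$ with $\lambda_l(r)=(d/r')_l/(d/r)_l$. Lieb's sharp HLS inequality \cite{Lieb} (see \cite{Beckner} for this form) and its dual read
\begin{equation}\label{HLS}
\|\cI_r^{1/2}f\|_2\le\|f\|_r,\qquad \|\cI_r^{1/2}f\|_{r'}\le\|f\|_2 .
\end{equation}
By \eqref{lead}, the exponents $p$ and $p'$ give the same $\phi$ and $\mu_q$, and
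\begin{equation}\label{factor}
K_p=K_{p'}\cI_p\qquad\text{for }p<2 .
\end{equation}

The next lemma adapts the comparison argument of Talenti \cite{Talenti} and Chiti \cite{Chiti}. It is analogous to Kulikov's contractive embeddings \cite{Kulikov}.

\begin{lem}\label{mono}
Under \eqref{range}, $N_q(u)\le\|u\|_p$. If $u\ge0$, then $N_q(u)$ is nonincreasing in $q$. If $p\ge2$, then $N_q(u)\to\|u\|_p$ as $q\downarrow p$.
\end{lem}

\begin{proof}
First let $u\ge0$ be continuous and nonzero. Then $F=\cP_su$ is positive and real-analytic, tends to $0$ at the boundary, and solves $-\Delta_{\mathbb H}F=stF$. Let $\Lambda(v)$ be the perimeter of a hyperbolic ball of volume $v$, and let $V(y)$ be the volume of $\{F>y\}$. By the hyperbolic isoperimetric inequality, the coarea formula and the divergence theorem, for a.e.\ $y$,
\[
\Lambda(V(y))^2\le\int_{\{F=y\}}|\nabla F|^{-1}\int_{\{F=y\}}|\nabla F|\le-V'(y)\,st\int_{\{F>y\}}F\ud V .
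\]
So the decreasing rearrangement $F^*$ is locally Lipschitz on $(0,\infty)$, and
\[
-(F^*)'(v)\le st\,\Lambda(v)^{-2}\int_0^vF^*.
\]
Equality holds for the radially decreasing function $\phi$. Hence $W=F^*\int_0^v\phi^*-\phi^*\int_0^vF^*$ satisfies $W'\ge0$ and $W(0)=0$, and
\[
(F^*)'\phi^*-F^*(\phi^*)'\ge st\,\Lambda^{-2}W\ge0 .
\]
Thus $F^*/\phi^*$ is nondecreasing. Let $q_1<q_2$ and normalize $N_{q_1}(u)=1$. There is $v_0$ with $F^*\le\phi^*$ on $(0,v_0)$ and $F^*\ge\phi^*$ on $(v_0,\infty)$. By convexity of $y^{q_2/q_1}$ and monotonicity of $F^*$,
\[
(F^*)^{q_2}-(\phi^*)^{q_2}\le\frac{q_2}{q_1}F^*(v_0)^{q_2-q_1}\big((F^*)^{q_1}-(\phi^*)^{q_1}\big).
\]
Integration gives $N_{q_2}(u)\le1$.

If $p\ge2$, then $2s\ge d$, so the kernel of $K_p$ is an approximate identity as $|\xi|\to1$. As $q\downarrow p$ we have $\int\phi^q\ud V\to\infty$, so $\mu_q\to\sigma$ weakly on $\overline{\B^n}$. Therefore $N_q(u)\to\|u\|_p$ for every continuous $u$, and $N_q(u)\le N_q(|u|)\le\|u\|_p$. For $p<2$ this inequality follows from \eqref{factor} and \eqref{HLS}. All assertions extend to $L^p$ by density.
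\end{proof}

The following lemma replaces concentration compactness. The idea is from \cite{DEFFL}; continuous paths of polarizations are also used in \cite{ZZ}.

\begin{lem}\label{conn}
Let $u\ge0$ and $\|u\|_p=1$. Then $u$ and $1$ lie in the same connected component of $\{f\in L^p:f\ge0,\ \|f\|_p=1,\ \delta(f)\le\delta(u)\}$.
\end{lem}

\begin{proof}
The component $\mathcal C$ containing $u$ is closed and invariant under $SO(n)$. Identify $L^p(\Sp^d)$ isometrically with $L^p(\R^d)$ by stereographic projection. In the half-space model, $N_q(f)^q$ is a multiple of
\[
\int_0^\infty\|G_y*f\|_q^q\,y^{-n}\ud y,\qquad G_y(x)=\Big(\frac y{y^2+|x|^2}\Big)^s .
\]
Let $f^a$ be the polarization of $f$ towards the half-space $\{x\cdot e<a\}$, and $\bar x$ the reflection of a point $x$ of this half-space. As $G_y$ is radially decreasing, $G_y*f^a(x)\ge\max\{G_y*f(x),G_y*f(\bar x)\}$, while the sum of the values at $x$ and $\bar x$ is unchanged. So $N_q(f^a)\ge N_q(f)$.

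The map $a\mapsto f^a\in L^p$ is continuous and tends to $f$ as $a\to\infty$. This is clear for $f\in C_c$, and it extends because polarization is a contraction in $L^p$. So $\mathcal C$ is invariant under polarizations. The symmetric decreasing rearrangement $\mathcal Rf$ is an $L^p$ limit of iterated polarizations \cite{VS}, hence $\mathcal R\mathcal C\subset\mathcal C$. Finally, the theorem on competing symmetries (\cite{CaLo}, \cite[Theorem 4.6]{LL}) provides a rotation $O$ of the sphere with $(\mathcal RO)^ju\to1$ in $L^p$. Thus $1\in\mathcal C$.
\end{proof}

\begin{lem}\label{sign}
Let $1<a<b<\infty$, and let $L:L^a\to L^b$ be a positivity preserving linear contraction. If $\|u\|_a=1$ and $m=\min\{\|u_+\|_a^a,\|u_-\|_a^a\}$, then $1-\|Lu\|_b^a\ge(1-a/b)m$.
\end{lem}

\begin{proof}
We have $\|Lu\|_b^b\le\|Lu_+\|_b^b+\|Lu_-\|_b^b\le m^{b/a}+(1-m)^{b/a}\le(1-m)^{b/a-1}$. So $\|Lu\|_b^a\le(1-m)^{1-a/b}\le1-(1-a/b)m$.
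\end{proof}

\subsection{Spectral gaps and local stability}\label{S22}

\subsubsection{Uniform spectral gaps}

By a \emph{Markov operator} we mean a map $Kf(\xi)=\int f(\eta)K(\xi,\mathrm d\eta)$ which commutes with $O(n)$, where each $K(\xi,\cdot)$ is a probability measure on $\Sp^d$. Integrals and norms of $Kf$ refer to a given radial probability measure $\mu$ on $\B^n$. Then $\int Kf=\int f$, and $K^*KY_l=A_lY_l$ for some numbers $A_l=A_l(K)\in[0,1]$.

\begin{lem}\label{gap}
Let $2\le p<q$, $K=K_p$ and $\mu=\mu_q$. Then $A_1=\frac{p-1}{q-1}$ and
\begin{equation}\label{ratio}
\frac{A_{l}}{A_{l+1}}\ge1+\frac{d\kappa}{3(d+l)}\qquad(l\ge0).
\end{equation}
\end{lem}

\begin{proof}
Write $\cP_sY_l=\phi_l(\varrho)Y_l$, where $\varrho$ is the hyperbolic distance to $0$, and put $m_l=\phi_l/\phi$. Then $A_l=\int m_l^2\ud\mu$. By \eqref{ode},
\[
\big(\sinh^d\!\varrho\,(\phi_{l+1}'\phi_l-\phi_l'\phi_{l+1})\big)'=(2l+d)\sinh^{d-2}\!\varrho\;\phi_l\phi_{l+1}.
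\]
With \eqref{lead}, this shows by induction that $\phi_{l+1}/\phi_l$ is positive and increasing. Moreover $m_l\to1$ as $\varrho\to\infty$, because $p\ge2$. So each $m_l$ is nondecreasing and $0\le m_{l+1}\le m_l\le1$.

We integrate the derivatives of $\phi^{q-2}\phi_l\phi_{l+1}\sinh^d\varrho$ and $\phi^{q-2}\phi_1^2\sinh^d\varrho$ over $(0,\infty)$. The boundary terms vanish, since $\phi^q\sinh^d\varrho\to0$ at both ends. With $M_j=\int m_1^j\ud\mu$, the relations \eqref{ladder} give
\begin{align}
(s+l)A_l&=(t+l)A_{l+1}+(q-2)t\int m_1m_lm_{l+1}\ud\mu,\label{rec1}\\
2sM_1&=d\int m_1^2\coth\varrho\ud\mu+(q-2)tM_3.\label{rec2}
\end{align}
Recall that $s=(p-1)t$ and $d=pt$. The case $l=0$ of \eqref{rec1} gives $A_1=M_2=\frac{p-1}{q-1}$. In \eqref{rec2} we use $\coth\varrho\ge1$ and $M_3\ge2M_2-M_1$ to get
\[
M_1\ge A_1\Big(1+\frac{q-p}{q+2p-4}\Big).
\]
Consequently,
\[
t+(q-2)tM_1\ge s+t(1-A_1)\frac{pq-2}{q+2p-4}\ge s+\frac{d\kappa}3,
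\]
because $1-A_1\ge\kappa$ and $3(pq-2)-p(q+2p-4)=2p(q-p)+4p-6>0$. Chebyshev's inequality for nondecreasing functions gives $\int m_1m_lm_{l+1}\ud\mu\ge\int m_1m_{l+1}^2\ud\mu\ge M_1A_{l+1}$. So \eqref{rec1} yields $(s+l)A_l\ge(s+l+d\kappa/3)A_{l+1}$, and \eqref{ratio} follows since $s<d$.
\end{proof}

For $2\le p<q$, we say that a Markov operator $K$ has \emph{type $(p,q)$} if
\begin{itemize}
\item[(K1)] $\|Kf\|_q\le\|f\|_p$;
\item[(K2)] $A_l\le(1-\frac\kappa7)\frac{p-1}{q-1}$ for $l\ge2$;
\item[(K3)] $\|Kf\|_2\le\|f\|_r$, where $\frac1r=\frac12+\theta$ and $\theta=\frac\kappa{28}$.
\end{itemize}
The local analysis uses only these three properties.

\begin{lem}\label{type}
Assume \eqref{range} and let $\mu=\mu_q$. If $p\ge2$, then $K_p$ has type $(p,q)$. If $p<2$, then $K_p=L\,\cI_p^{1/2}$, where $\cI_p^{1/2}$ preserves positivity and $L$ has type $(2,q)$.
\end{lem}

\begin{proof}
Let $p\ge2$. Lemma \ref{mono} is (K1). By \eqref{ratio}, $A_l$ decreases and $A_2\le A_1/(1+\kappa/6)$, which gives (K2). If $\frac1r=\frac12+\frac\kappa{14}$, then $\frac1{r'}\ge\frac37$ and
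\[
\frac{\lambda_l(r)}{\lambda_{l+1}(r)}=1+\frac{d\kappa/7}{d/r'+l}\le1+\frac{d\kappa}{3(d+l)} .
\]
Thus $A_l\le\lambda_l(r)$, and \eqref{HLS} gives (K3), even with $\theta=\kappa/14$.

Let $p<2$. Frullani's integral gives
\[
\log\lambda_l(p)=\int_0^1(y^l-1)\frac{y^{s-1}-y^{t-1}}{(1-y)\log(1/y)}\ud y .
\]
The weight is positive, and $Y_l\mapsto y^lY_l$ is the classical Poisson integral. After truncating the integral near $y=1$ and expanding the exponential, we see that $\cI_p^{1/2}$ is a limit of positivity preserving operators. So $L=K_{p'}\cI_p^{1/2}$ is Markov, and it satisfies (K1) by \eqref{HLS}.

Put $\kappa_1=1-p/p'=2-p$ and $\kappa_2=1-p'/q$, so that $1-2/q\le\kappa=\kappa_1+\kappa_2-\kappa_1\kappa_2$. We have $A_l(L)=\lambda_l(p)A_l(K_{p'})$ and $1-\lambda_2(p)/\lambda_1(p)=\kappa_1t/(t+1)\ge\kappa_1/3$. Hence $A_1(L)=1/(q-1)$ and, for $l\ge2$,
\[
A_l(L)/A_1(L)\le(1-\kappa_1/7)(1-\kappa_2/7)\le1-\kappa/7 .
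\]
Finally, $L$ satisfies the bound in (K3) with $\theta=\kappa_1/4$ by \eqref{HLS}, and with $\theta=\kappa_2/14$ by the first part. One of these numbers is at least $\kappa/28$.
\end{proof}

\subsubsection{Perturbations with small support}

Let $K$ have type $(p,q)$ with $q\le2p$. Then $\kappa\le\frac12$ and $k-1\le2\kappa$. For $0\le f\in L^p$ define
\[
\Delta(f)=\int(f^p-1)-\frac1k\int\big((Kf)^q-1\big).
\]
Concavity of $y^{1/k}$ shows that
\begin{equation}\label{Delta}
\|f\|_p^p-\|Kf\|_q^p\ge\Delta(f).
\end{equation}

\begin{lem}\label{small}
There are absolute constants $c_1,C>0$ with the following property. Let $1\le g\in L^p$, $E=\{g>1\}$ and $m=\int(g^p-1)$. If $\sigma(E)\le c_1$, then
\[
\Delta(g)\ge\kappa\big(c_1m-2m^2-C\sigma(E)\big).
\]
\end{lem}

\begin{proof}
We take $c_1\le\frac14$; the constants $C$ below do not depend on it. By (K1),
\begin{equation}\label{trivial}
\Delta(g)\ge m-\tfrac1k\big((1+m)^k-1\big)\ge-\kappa m^2 ,
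\end{equation}
which settles the case $m\ge c_1$.

\medskip\noindent\textbf{Case 1:} $p\le56$. Let $m\le1$, $h=g-1$, $z=Kh$ and $G(y)=y^q-y^p$. By (K1), $\int z^q\le\int h^p\le m$. Jensen's inequality for the convex function $(1+y)^p-y^p$ gives $\int[(1+z)^p-z^p]\le1+m-\int h^p$. Therefore
\[
\int\big((1+z)^q-1\big)\le m+\int\big[G(1+z)-G(z)\big].
\]
For $z\le1$, both $G(1+z)$ and $-G(z)$ are at most $C\kappa z$. For $y\ge1$ we have $G'(y)\le C\kappa y^{q-1}(1+\log y)$. Hence $G(1+z)-G(z)\le\frac\kappa4z^q+C\kappa z$ for all $z\ge0$. Since $\int z=\int_Eh$, Young's inequality gives
\[
\int\big((Kg)^q-1\big)\le\big(1+\tfrac\kappa2\big)m+C\kappa\sigma(E).
\]
As $1/k=1-\kappa$, we obtain $\Delta(g)\ge\frac\kappa2m-C\kappa\sigma(E)$.

\medskip\noindent\textbf{Case 2:} $p>56$. By monotone approximation we may assume that $g$ is simple, constant on sets $E_1,\dots,E_N$ of positive measure which partition $E$. Consider
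\[
J=\Delta-\kappa(c_1m-2m^2)
\]
on the functions which equal $1$ off $E$ and a constant $\ge1$ on each $E_j$. We have $J(1)=0$, and $J\ge\kappa(m^2-c_1m)$ by \eqref{trivial}. So $J$ has a minimizer, which we now call $g$. It satisfies $m\le c_1$ and $-\kappa m\le J(g)\le0$. It suffices to prove $m\le C\sigma(E)$ for this minimizer. Put
\[
U=Kg,\quad w=p\log g,\quad W=q\log U,\quad a_i=\int_{\{g>1\}}w^ie^w,\quad \tau=1-c_1\kappa+4\kappa m .
\]
Then $w,W\ge0$, $m\le a_0\le2c_1$ and $|\log\tau|\le\kappa$. On $\B^n\times\Sp^d$ define the measures
\[
\mathrm d\pi=K(\xi,\mathrm d\eta)\ud\mu(\xi),\qquad \mathrm d\nu=g(\eta)U(\xi)^{q-1}\ud\pi,\qquad \mathrm d\tilde\nu=(1+\tfrac w2)\ud\nu ,
\]
and write $\nu[\cdot]$, $\tilde\nu[\cdot]$ for the integrals.

\emph{Step 1: the variations.} On each $E_j$ where $g>1$, the first variation gives
\begin{equation}\label{EL}
\int_{\B^n\times E_j}U^{q-1}\ud\pi=\tau\int_{E_j}g^{p-1}.
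\end{equation}
In particular $\nu[w^i]=\tau a_i$ for $i=1,2$. The variation $g(1+\e w)$ is admissible for small $|\e|$, and the second derivative of $J$ along it is nonnegative:
\[
(q-1)\int U^{q-2}\big(K(gw)\big)^2\le\tau(p-1)a_2+4\kappa p\,a_1^2 .
\]
Jensen's inequality for $y\log y$ gives $K(gw)\ge UW/k$. Since $q'\le p'\le2$, it follows that $\nu[W]\le k\tau a_1$ and $\nu[wW]\le\tau a_2+8\kappa a_1^2$. Thus
\begin{equation}\label{s1}
\tilde\nu[W-w]\le C\kappa(a_1+a_1^2).
\end{equation}
The function $Z\log(2+q'\log Z)$ is convex for $Z\ge1$. Take $Z=U^{q-1}$ and apply Jensen's inequality with \eqref{EL}. If $g>1$ on $E_j$, we find that the $\nu$-average of $\log(2+W)$ over $\B^n\times E_j$ is at least
\[
\log\big(2+q'\log\tau+\tfrac{q'}{p'}w\big)\ge\log\big((1-\kappa)(2+w)\big),
\]
where we used $q'/p'\ge1-\kappa$. Where $g=1$ we have $W\ge w=0$. Hence
\begin{equation}\label{s2}
\tilde\nu\Big[\log\frac{2+W}{2+w}\Big]\ge-C\kappa(a_0+a_1).
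\end{equation}

\emph{Step 2: comparison with \textup{(K3)}.} Put
\[
\Phi_1=(1+\tfrac w2)e^w,\qquad\Phi_2=(1+\tfrac W2)e^W,\qquad\Phi=\Phi_1^{1/2+\theta}\Phi_2^{1/2}.
\]
The density of $\tilde\nu$ with respect to $\pi$ is $\Theta=(1+\frac w2)e^{w/p+W/q'}$. The relevant masses are
\[
M=\tilde\nu[1]=\int U^q+\frac{\tau a_1}2,\quad M_1=\int\Phi_1=1+m+\frac{a_1}2,\quad M_2=\int\Phi_2=\int U^q+\frac{\nu[W]}2 .
\]
From $J(g)\le0$ and (K1) we have $1+m\le\int U^q\le4$. So $M_1-M\le C\kappa a_1$, $M_2-M\le C\kappa a_1$ and $M\le4+a_1$. By (K3), $\int\Phi\ud\pi\le M_1^{1/2+\theta}M_2^{1/2}$. Concavity of the logarithm and $\log y\le y-1$ now give
\begin{align}
\tilde\nu\Big[\log\frac\Phi\Theta\Big]&\le M\log\frac{M_1^{1/2+\theta}M_2^{1/2}}M\notag\\
&\le\theta M(M_1-1)+\frac{M_1-M}2+\frac{M_2-M}2\le C\kappa(a_0+a_1+a_1^2).\label{s3}
\end{align}
On the other hand, pointwise,
\[
\log\frac\Phi\Theta\ge\Big(\theta-\frac\kappa p\Big)w+\frac12\log\frac{2+W}{2+w}-\Big(\frac12-\frac1q\Big)(W-w).
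\]
Here $\theta-\kappa/p\ge\kappa/56$ and $\tilde\nu[w]\ge\tau a_2/2$. Combining \eqref{s1}, \eqref{s2} and \eqref{s3}, we get
\[
a_2\le C_1(a_0+a_1+a_1^2)
\]
with $C_1\ge1$ absolute. Fix $c_1=1/(4C_1)$. Since $a_1^2\le a_0a_2\le2c_1a_2$, we obtain $a_2\le C_2a_0$ with $C_2$ absolute. Splitting the integral $a_0$ at $w=\sqrt{2C_2}$ gives $a_0\le e^{\sqrt{2C_2}}\sigma(E)+a_0/2$. Thus $m\le a_0\le C\sigma(E)$.
\end{proof}

\subsubsection{The local estimate}

\begin{pro}\label{local}
There are absolute constants $\kappa_0,\e_0,c\in(0,\frac12)$ with the following property. Let $K$ have type $(p,q)$ with $\kappa\le\kappa_0$. If $f\ge0$, $h=f^{p/2}-1\perp\cH$ and $\e=\|h\|_2\le\e_0$, then $\Delta(f)\ge c\kappa\e^2$.
\end{pro}

\begin{proof}
Let $\gamma\in(0,\frac1{10}]$, to be fixed later; the constants $C$ do not depend on it. Put $a=1+\gamma/p$, $b=1-\gamma/p$ and
\[
f_-=\min\{f,b\},\qquad f_0=\min\{\max\{f,b\},a\},\qquad f_+=\max\{f,a\}.
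\]
Let $U,U_-,U_0,U_+$ be the images of $f,f_-,f_0,f_+$ under $K$, and set
\[
E=\{f\notin[b,a]\},\qquad m=\int(f_+^p-a^p),\qquad x=p(f_0-1)\in[-\gamma,\gamma].
\]
We have $|x|\le3|h|$ everywhere. Off $E$ we also have $|h|\le|x|$ and $|x-2h|\le C\gamma|h|$. On $E$ we have $|x|=\gamma$ and $h^2\le1+f_+^p-a^p$. It follows that
\begin{equation}\label{sizes}
\sigma(E)\le\sigma(|x|>\tfrac\gamma2)\le\frac{C\e^2}{\gamma^2},\qquad m\le\frac{C\e^2}\gamma,\qquad \e^2\le\|x\|_2^2+m+\sigma(E).
\end{equation}

\emph{Step 1: splitting.} Write $\Delta(f)=\cE(f)-\int\psi(U)$, where
\[
\cE(f)=\int f^p-\int(Kf)^p,\qquad\psi(y)=\tfrac1k(y^q-1)-(y^p-1)\ge0 .
\]
From $z^p=p(p-1)\int_0^\infty y^{p-2}(z-y)_+\ud y$ we get
\[
\cE(f)=p(p-1)\int_0^\infty y^{p-2}\int\min\{K(f-y)_+,K(y-f)_+\}\ud\mu\ud y .
\]
Truncating $f$ to an interval does not increase the integrand for $y$ in that interval, and makes it vanish for other $y$. So $\cE(f)\ge\cE(f_-)+\cE(f_0)+\cE(f_+)$.

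Let $\bar U$ be the truncation of $U$ to $[b,a]$. The function $\psi$ decreases on $[0,1]$ and increases on $[1,\infty)$. Also $U_-\le\min\{U,b\}$ and $U_+\ge\max\{U,a\}$. Therefore
\[
\psi(U)\le\psi(\bar U)+[\psi(U_+)-\psi(a)]+[\psi(U_-)-\psi(b)] .
\]
As $\psi$ is a convex function of $y^p$ and $\psi(0)=\kappa$, the last bracket is at most $2\kappa(b^p-U_-^p)$. On $[b,a]$ we have $|\psi'|\le C\kappa\gamma p$. Moreover $U-U_0=(U_+-a)-(b-U_-)$, so
\[
p|\bar U-U_0|\le p(U_+-a)+\min\{p(b-U_-),2\gamma\}\le p(U_+-a)+2(b^p-U_-^p).
\]
Now $p\int(U_+-a)=p\int(f_+-a)\le m$ and $\int(b^p-U_-^p)\le\cE(f_-)+\sigma(E)$. If $\kappa_0$ is small, then $\cE(f_-)$ absorbs the error $C\kappa\cE(f_-)$, and we obtain
\begin{equation}\label{split}
\Delta(f)\ge\Delta(f_0)+[\Delta(f_+)+\psi(a)]-C\kappa\gamma m-C\kappa\sigma(E).
\end{equation}

\emph{Step 2: the upper part.} Let $g=f_+/a$. Then $\int(g^p-1)=m/a^p$ and
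\[
\Delta(f_+)+\psi(a)=a^q\Delta(g)-(a^{q-p}-1)m .
\]
Take $\e_0$ so small, depending on $\gamma$, that $\sigma(E)\le c_1$ and $m\le\gamma$. Since $a^{q-p}-1\le C\kappa\gamma$, Lemma \ref{small} gives
\begin{equation}\label{upper}
\Delta(f_+)+\psi(a)\ge(c_1-C\gamma)\kappa m-C\kappa\sigma(E).
\end{equation}

\emph{Step 3: the middle part.} Let $\cV(x)=\|x\|_2^2-\|Kx\|_2^2$, the mean variance of $x$ under $K(\xi,\cdot)$. Taylor's formula gives
\[
\cE(f_0)\ge\frac{1-\gamma}{2p'}\cV(x),\qquad\psi(U_0)\le(1+C\gamma)\frac{k-1}2(Kx)^2 .
\]
Hence $2\Delta(f_0)\ge(1-2\gamma)B(x)+\frac\gamma2\cV(x)-C\gamma\kappa\e^2$, where
\[
B(x)=\frac1{p'}\cV(x)-(k-1)\|Kx\|_2^2=\frac1{p'}\Big(\|x\|_2^2-\frac{q-1}{p-1}\|Kx\|_2^2\Big).
\]
Let $\Pi$ be the orthogonal projection onto $\cH$. Using the first expression for $B$ on $\cH$, and the second with (K2) on $\cH^\perp$, we get $B(x)\ge\frac\kappa{14}\|x\|_2^2-3\kappa\|\Pi x\|_2^2$.

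Since $\int\eta_1^2=1/n$ and $\int\eta_1^4\le3/n^2$, we have $\|Y\|_4\le C\|Y\|_2$ on $\cH$. So, for small $\e_0$,
\[
\|\Pi x\|_2=\|\Pi(x-2h)\|_2\le C\gamma\e+C\sigma(E)^{1/4}\e\le C\gamma\e .
\]
Together with \eqref{split} and \eqref{upper}, this gives
\begin{equation}\label{almost}
\Delta(f)\ge\frac\kappa{40}\|x\|_2^2+(c_1-C\gamma)\kappa m+\frac\gamma4\cV(x)-C_3\kappa\sigma(E)-C\gamma\kappa\e^2
\end{equation}
with $C_3$ absolute.

\emph{Step 4: absorbing $\sigma(E)$.} Let $z=(|x|-\gamma/2)_+$. Variances do not increase under $1$-Lipschitz maps. So (K3), H\"older's inequality and \eqref{sizes} give
\[
\cV(x)\ge\cV(z)\ge\big(1-\sigma(z>0)^{\kappa/14}\big)\|z\|_2^2
\ge\frac{\gamma^2}8\,\kappa\sigma(E)\min\Big\{\frac1{\kappa_0},\frac1{14}\log\frac{\gamma^2}{C\e_0^2}\Big\}.
\]
If $\kappa_0$ and $\e_0$ are small in terms of $\gamma$, then $\frac\gamma4\cV(x)\ge(C_3+1)\kappa\sigma(E)$. Then \eqref{almost} and \eqref{sizes} give $\Delta(f)\ge(c-C\gamma)\kappa\e^2$ for small $\gamma$. We fix $\gamma$ first, and then $\kappa_0$ and $\e_0$.
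\end{proof}

\begin{pro}\label{local2}
There are absolute constants $\e_1,c\in(0,1)$ with the following property. Let $L$ have type $(2,q)$, and let $h\ge-1$, $h\perp\cH$ and $q\|h\|_2^2\le\e_1$. Then
\[
\|1+Lh\|_q^2\le1+\big(1-c(1-2/q)\big)\|h\|_2^2 .
\]
\end{pro}

\begin{proof}
Here $\kappa=1-2/q$. If $\kappa\le\kappa_0$, apply Proposition \ref{local} and \eqref{Delta}. Otherwise $a=\min\{1,q-2\}\ge\kappa_0$. Let
\[
R(y)=(1+y)^q-1-qy-\tfrac{q(q-1)}2y^2=q(q-1)y^2\int_0^1(1-\tau)\big[(1+\tau y)^{q-2}-1\big]\ud\tau .
\]
Then $R\le0$ on $[-1,0]$. For $y\ge0$ and $\lambda\ge1$ we have $(1+\lambda y)^{q-2}-1\ge\lambda^a[(1+y)^{q-2}-1]$, by convexity if $q\ge3$ and by concavity if $q<3$. Therefore $R(y)\le\lambda^{-2-a}|1+\lambda y|^q$ for all $y\ge-1$.

Let $\e=\|h\|_2>0$ and $\lambda=(q\e^2)^{-1/2}$. Applying (K1) to $1+\lambda h$ gives $\int|1+\lambda Lh|^q\le(1+1/q)^{q/2}\le2$. With (K2) we get, for small $\e_1$,
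\[
\int(1+Lh)^q\le1+\frac q2\Big(1-\frac\kappa7\Big)\e^2+2(q\e^2)^{1+a/2}\le1+\frac q2\Big(1-\frac\kappa{14}\Big)\e^2 .
\]
Raising this to the power $2/q$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{S23}

We use the refined Young inequality \cite[Lemma 2.1]{Aldaz}: for $a,b\ge0$ and $1<r<\infty$,
\begin{equation}\label{young}
\frac{(a^{r/2}-b^{r'/2})^2}{\max\{r,r'\}}\le\frac{a^r}r+\frac{b^{r'}}{r'}-ab\le\frac{(a^{r/2}-b^{r'/2})^2}{\min\{r,r'\}} .
\end{equation}
Normalize $\|u\|_p=1$. Minimizing in $\lambda$ gives
\begin{equation}\label{Dform}
D(u)^2=1-\sup_\Psi\Big(\int u_\Psi\sg{p/2}\Big)^2,\qquad
D(u)^2\le\inf_{\pm,\Psi}\big\|\pm u_\Psi\sg{p/2}-1\big\|_2^2\le2D(u)^2 .
\end{equation}
In particular, $D\le1$ and $D$ is continuous on the unit sphere of $L^p$. The same holds for $D^*$.

\medskip\noindent\textbf{Case 1:} $u\ge0$ and $p\ge2$. By Lemma \ref{mono}, $\delta(u)$ is nondecreasing in $q$, so we may assume $\kappa\le\kappa_0$. Suppose first that $D(u)\le\e_0/2$. By Lemma \ref{center}, applied to $u^{p/2}$ with exponent $2$, there is $\Psi$ such that $f=(1-D(u)^2)^{-1/p}u_\Psi$ satisfies $f^{p/2}-1\perp\cH$. Here $\e^2=D(u)^2/(1-D(u)^2)$ and $\|f\|_p^p=1+\e^2$. Proposition \ref{local} and \eqref{Delta} give
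\[
\delta(u)\ge\frac{c\kappa\e^2}{1+\e^2}=c\kappa D(u)^2.
\]
If $D(u)>\e_0/2$, Lemma \ref{conn} provides $f\ge0$ with $D(f)=\e_0/2$ and $\delta(f)\le\delta(u)$. Then $\delta(u)\ge c\kappa\e_0^2/4$, which suffices since $D(u)\le1$.

\medskip\noindent\textbf{Case 2:} $u\ge0$ and $p<2$. Let $T=T(u)=\sup_\Psi\int u_\Psi\in(0,1]$, which is continuous in $u$. We claim that
\begin{equation}\label{Tbound}
\delta(u)\ge c\kappa\min\{1-T,\,1/p'\}.
\end{equation}
By Lemma \ref{mono} we may assume $q\le2p'$. Note that $q-2>p'-2\ge2-p$, so $\kappa\le2(1-2/q)$.

Suppose first that $1-T^2\le\e_1/(4p')$. Take $\Psi$ from Lemma \ref{center} and let $f=u_\Psi/T$. Then $\cI_p^{1/2}f=1+h$ with $h\ge-1$ and $h\perp\cH$. By \eqref{HLS}, $\|h\|_2^2\le T^{-2}-1\le\e_1/q$. Lemma \ref{type} and Proposition \ref{local2} give $N_q(f)^2\le1+(1-c\kappa)(T^{-2}-1)$. Hence
\[
\delta(u)\ge\tfrac12\big(1-N_q(u)^2\big)\ge c\kappa(1-T^2).
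\]
For larger values of $1-T^2$, Lemma \ref{conn} gives $\delta(u)\ge c\kappa/p'$ as in Case 1. This proves \eqref{Tbound}. By \eqref{young} with $b=1$ we have $D(u)^2\le\min\{p'(1-T),1\}$, and the lower bound in \eqref{main} follows.

\medskip\noindent\textbf{Case 3:} general $u$. With $m=\min\|u_\pm\|_p^p$, we have $D(u)\le D(|u|)+2\sqrt m$. Moreover $\delta(u)\ge\delta(|u|)$, and $\delta(u)\ge\kappa m$ by Lemma \ref{sign}. So the lower bound follows from Cases 1 and 2.

\medskip
For the upper bound we use $|a|^p-1-p(a-1)\le2p(a\sg{p/2}-1)^2$. This follows from \eqref{young} if $a\ge0$, and from Young's inequality if $a<0$. Since $N_q(u)\ge\pm\int u_\Psi$,
\[
\delta(u)\le p\Big(1\mp\int u_\Psi\Big)\le2p\big\|\pm u_\Psi\sg{p/2}-1\big\|_2^2 ,
\]
and \eqref{Dform} completes the proof of \eqref{main}. The last assertion of the theorem is proved in Subsection \ref{S32}.\qed

\begin{proof}[Proof of Corollary \ref{C}]
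(1) By \eqref{factor} and Lemma \ref{mono}, $N_q(u)\to\|\cI_pu\|_{p'}$ as $q\downarrow p'$. So $1-\|\cI_pu\|_{p'}^p\ge c_0(2-p)D(u)^2/p'$. The left side is at most $p(1-\int u\,\cI_pu)$.

(2) Take $u=e^{w/p}$ and $q=kp$. The distance $D(u)$ does not depend on $p$. Since $P^d\ud\sigma$ is a probability measure,
\[
(\cP_su)^p=\Big(\int(e^wP^{-d})^{1/p}P^d\ud\sigma\Big)^p\ \downarrow\ \exp\Big(\cP_dw-\int P^d\log P^d\ud\sigma\Big)\qquad(p\to\infty).
\]
The same holds for $w=0$. By dominated convergence, $N_{kp}(u)^p\to\|e^{\cP_dw}\|_{L^k(\nu_k)}$.
\end{proof}

\section{Stability for the dual operator}\label{S3}

Let $K=K_p$ and $\mu=\mu_q$, so that $\mathrm d\mu=\omega^{q'}\ud\xi$. Write $v=\omega g$, and take norms of $g$ and $Kf$ with respect to $\mu$. Then $\|v\|_{L^{q'}(\B^n)}=\|g\|_{q'}$ and $S_{\alpha,\beta}v=c_{\alpha,\beta}K^*g$.

\subsection{Proof of Theorem \ref{T2}}

Normalize $\|g\|_{q'}=1$. Since $\|K^*g\|_{p'}\ge|\int g|$, the bound $\delta^*\le4q'(D^*)^2\le8(D^*)^2$ follows as in Subsection \ref{S23}. For the lower bound, note that $1-q'/p'=\kappa q'/p\ge\kappa/q$. So Lemma \ref{sign} reduces the proof to $v\ge0$, as in Case 3 above.

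Let $\|K^*g\|_{p'}=1-\e$, so that $\delta^*(v)\ge\e$. We must show that $D^*(v)^2\le Cq\e/\kappa$. As $D^*\le1$, we may assume that $q\e/\kappa$ is below a small absolute constant. Choose $f\ge0$ with $\|f\|_p=1$ and $\int gKf=1-\e$, and put $U=Kf$. Then $1-\e\le\|U\|_q\le1$ and $\delta(f)\le p\e$. By \eqref{young},
\[
\|g^{q'/2}-U^{q/2}\|_2^2\le q\e .
\]
These facts are unchanged when one M\"obius transformation is applied to both $f$ and $v$. So it suffices to find one after which
\begin{equation}\label{goal}
\|U^{q/2}-1\|_2^2\le Cq\e/\kappa .
\end{equation}
For any $\hat f\ge0$, \eqref{young} also gives
\begin{equation}\label{y2}
\|(K\hat f)^{q/2}-1\|_2^2\le\int(K\hat f)^q-1+q\Big(1-\int\hat f\Big).
\end{equation}

\noindent\textbf{Case 1:} $p<2$. Since $p'\e/\kappa\le q\e/\kappa$ is small, \eqref{Tbound} yields $1-T(f)\le C\e/\kappa$. Arrange that $\int f=T(f)$. Then \eqref{y2} with $\hat f=f$ gives \eqref{goal}.

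\medskip\noindent\textbf{Case 2:} $p\ge2$. By Theorem \ref{T1} and \eqref{Dform}, we can arrange that $\rho=\|f^{p/2}-1\|_2^2\le Cp\e/\kappa$. Then $k\rho\le Cq\e/\kappa\le1$. Let $\hat f=\max\{f,4^{-1/p}\}$ and $\hat U=K\hat f\ge U$. The set $\{\hat f\ne f\}$ has measure at most $4\rho$, so
\[
1\le\int\hat f^p\le1+\rho,\qquad\int\hat U^q\le(1+\rho)^k\le1+2k\rho .
\]
Since $y^2-1-2\log y\le C(y-1)^2$ for $y\ge\frac12$,
\[
p\Big(1-\int\hat f\Big)\le\int\big(\hat f^p-1-p\log\hat f\big)\le C\rho .
\]
Thus \eqref{y2} gives $\|\hat U^{q/2}-1\|_2^2\le Ck\rho$. Finally,
\[
\|\hat U^{q/2}-U^{q/2}\|_2^2\le\int\hat U^q-\int U^q\le2k\rho+q\e ,
\]
and \eqref{goal} follows.\qed

\subsection{Optimality}\label{S32}

\textbf{The constants.} We have $A_1=\frac{p-1}{q-1}$ throughout \eqref{range}, by Lemma \ref{gap} and \eqref{factor}. The operator $K^*K$ is a convolution with a probability measure on the sphere. By the Funk--Hecke formula, $A_1$ and $A_2$ are the means of $z$ and $\frac{nz^2-1}{n-1}$ under one probability measure on $[-1,1]$. Since $\frac n{n-1}(1-z^2)\le4(1-z)$,
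\[
1-A_2/A_1\le1-A_2\le4(1-A_1)=4q'\kappa\le8\kappa .
\]
Let $\|Y_2\|_2=1$, $u_\e=1+\e Y_2$ and $v_\e=\omega(1+\e KY_2)$. Expanding as $\e\to0$ gives
\[
\delta(u_\e)\sim\frac{p(p-1)}2\Big(1-\frac{A_2}{A_1}\Big)\e^2,\qquad
\delta^*(v_\e)\sim\frac{q'(q'-1)}2\Big(1-\frac{A_2}{A_1}\Big)A_2\e^2 .
\]
Near the point $1$, the sets $\{\lambda(1_\Psi)^{p/2}\}\subset L^2(\sigma)$ and $\{\lambda(K1_\Psi)^{q/2}\}\subset L^2(\mu)$ are smooth submanifolds, with tangent spaces $\cH$ and $K\cH$. No other points accumulate at $1$, because $(1_\Psi)^{p/2}$ and $(K1_\Psi)^{q/2}$ are unit vectors that tend weakly to $0$ as $|\Psi(0)|\to1$. Since $Y_2\perp\cH$ and $KY_2\perp K\cH$,
\[
D(u_\e)^2\sim\tfrac14p^2\e^2,\qquad D^*(v_\e)^2\sim\tfrac14(q')^2A_2\e^2.
\]
Therefore
\[
\lim_{\e\to0}\frac{p'\,\delta(u_\e)}{D(u_\e)^2}=\lim_{\e\to0}\frac{q\,\delta^*(v_\e)}{D^*(v_\e)^2}=2\Big(1-\frac{A_2}{A_1}\Big)\le16\kappa .
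\]
This proves the last assertions of Theorems \ref{T1} and \ref{T2}.

\medskip\noindent\textbf{The distance functionals.} Let $F=f\sg{p/2}$. If $p\ge2$, then pointwise
\[
|f-1|^p+|f-1|^2\le(2^{p-2}+4)(F-1)^2 .
\]
If $p<2$, then $|f-1|\le2|F-1|(1+|F-1|)^{2/p-1}$. H\"older's inequality then gives $\|f-1\|_p\le4\|F-1\|_2$ whenever $\|F-1\|_2\le1$. The same bound holds in $L^{q'}(\mu)$. So Theorems \ref{T1} and \ref{T2} imply Theorem B.

For $p<2$ there is no reverse comparison. If $u=1+\mathbf 1_E$ and $\sigma(E)\to0$, then $\mathbf 1_E/\|\mathbf 1_E\|_2$ is asymptotically orthogonal to $\cH$. So $D(u)^2$ is comparable to $\sigma(E)$, while $\|u-1\|_p^2=\sigma(E)^{2/p}$.

\section{Appendix: conformal invariance and the Poisson transform}

\textbf{M\"obius transformations.} The identity $P(\Psi\xi,\Psi\eta)|\Psi'(\eta)|=P(\xi,\eta)$ and $s+t=d$ give
\[
\cP_s(u_\Psi)=(\cP_su)\circ\Psi,\qquad Q_{\alpha,\beta}(u_\Psi)=|\Psi'|^{n/q}(Q_{\alpha,\beta}u)\circ\Psi .
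\]
Hence $\delta$, $\delta^*$ and the pairing $\int v\,Q_{\alpha,\beta}u\ud\xi$ are invariant.

\begin{lem}\label{center}
Let $1<p<\infty$, and let $0\le u\in L^p$ be nonzero. Then $\sup_\Psi\int u_\Psi$ is attained, and a maximizer satisfies $\int u_\Psi\eta_i=0$ for $i=1,\dots,n$.
\end{lem}

\begin{proof}
We have $\int u_\Psi=\cP_su(\Psi(0))$. The functions $P(\xi,\cdot)^s$ are unit vectors in $L^{p'}$ and tend weakly to $0$ as $|\xi|\to1$. So $\cP_su$ attains its maximum. If it does so at $\Psi(0)$, then $0=\nabla\cP_s(u_\Psi)(0)=2s\int u_\Psi\,\eta\ud\sigma$.
\end{proof}

\noindent\textbf{Radial parts.} Let $|\xi|=\tanh(\varrho/2)$. By the Funk--Hecke formula, $\cP_sY_l=\phi_l(\varrho)Y_l(\xi/|\xi|)$. Since $-\Delta_{\mathbb H}P^s=stP^s$,
\begin{equation}\label{ode}
\phi_l''+d\coth\varrho\;\phi_l'-\frac{l(l+d-1)}{\sinh^2\varrho}\phi_l+st\,\phi_l=0 .
\end{equation}
The solutions that are bounded near $0$ form a one-dimensional space. Expand $(1-2\xi\cdot\eta+|\xi|^2)^{-s}$ and use $\int(2\xi\cdot\eta)^lY_l(\eta)\ud\sigma=\frac{l!}{(n/2)_l}|\xi|^lY_l(\xi/|\xi|)$. This gives
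\begin{equation}\label{lead}
\phi_l(\varrho)\sim\frac{(s)_l}{(n/2)_l}\Big(\frac\varrho2\Big)^l\quad(\varrho\to0),\qquad\text{and so}\qquad\cP_sY_l=\frac{(s)_l}{(t)_l}\cP_tY_l ,
\end{equation}
because \eqref{ode} is symmetric in $s$ and $t$. Finally,
\begin{equation}\label{ladder}
\phi_{l+1}'+(l+d)\coth\varrho\;\phi_{l+1}=(s+l)\phi_l,\qquad
\phi_l'-l\coth\varrho\;\phi_l=-(t+l)\phi_{l+1}.
\end{equation}
To see this, let $z$ be the left side of the first identity. Equation \eqref{ode} with index $l+1$ is equivalent to $z'-l\coth\varrho\;z=-(s+l)(t+l)\phi_{l+1}$. Applying $\partial_\varrho+(l+d)\coth\varrho$ shows that $z$ solves \eqref{ode} with index $l$. It is bounded near $0$, so \eqref{lead} identifies it as $(s+l)\phi_l$. Both identities follow.

\end{document}
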